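\documentclass[12pt,reqno,oneside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\vol}{\mathrm{vol}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tr}{\operatorname{tr}}
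\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title[Tilt estimates and planar tangent cones]{Tilt estimates and planar tangent cones for abelian Higgs fields in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider abelian Higgs critical points on a closed four-manifold, with bounded energy and bounded Morse index. We prove that every tangent cone to their limit varifold is a finite union of planes with integer multiplicities. The same holds for limits of minimal surfaces of bounded area and index in any codimension. The key estimate comes from testing stability with almost conformal vector fields.
\end{abstract}

\maketitle

\subsection*{AI usage statement}
This paper was produced by an AI language model. It has not been checked by a human referee.

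\section{Introduction}

Minimal submanifolds can be approximated by solutions of elliptic systems whose energy concentrates at a small scale. The standard model for hypersurfaces is the Allen--Cahn equation. In codimension two it is the self-dual abelian Higgs model. For a section $u$ and a unitary connection $\nabla$ of a Hermitian line bundle over a closed oriented Riemannian manifold $(M,g)$, the energy is
\begin{equation}\label{eq:energy}
E_\eps(u,\nabla)\coloneqq\frac12\int_Me_\eps\,d\vol_g,\qquad
e_\eps\coloneqq|\nabla u|^2+\eps^2|F_\nabla|^2+\frac{(1-|u|^2)^2}{4\eps^2}.
\end{equation}
The Morse index of a critical point in an open set $\Omega$ is the largest dimension of a space of variations, compactly supported in $\Omega$, on which $\delta^2E_\eps$ is negative definite. Index zero is called stability. Pigati and Stern \cite{PS} showed that, along critical points of bounded energy with $\eps\to0$, the measures $\frac1{2\pi}e_\eps\,d\vol_g$ subconverge to a stationary integral varifold $V$ of codimension two. They asked how this conclusion improves under an index bound.

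\medskip

In codimension one, the stable case is covered by \cite{Ton,TW,Wic}. In codimension two, limits of minimisers minimise area \cite{PPS}, and finer results are available at multiplicity one \cite{DHP} and for minimisers near a smooth limit \cite{LO}. For stable solutions, Badran \cite{Bad} classified those of quadratic energy growth on $\R^4$, in analogy with Micallef's theorem \cite{Mic}. Badran, Guaraco and Halavati \cite{BGH} then proved that in dimension three $V$ is a union of immersed geodesics. Equivalently, all of its tangent cones are unions of lines. We prove the corresponding statement in dimension four, at arbitrary multiplicity, and with stability weakened to bounded index.

By a \emph{cylindrical cone} we mean a stationary varifold
\begin{equation}\label{eq:cone}
\C=\sum_{i=1}^qm_i|H_i|,\qquad H_i=\{yX+tv_i:y\in\R,\ t\geq0\},
\end{equation}
where $X$ is a unit vector, the $v_i\perp X$ are distinct unit vectors, and the $m_i$ are positive integers. Stationarity means $\sum m_iv_i=0$. The $H_i$ are the \emph{arms}, $\R X$ is the \emph{axis}, and the density is $\frac12\sum m_i$. The cone is \emph{paired} if $\sum m_i\delta_{v_i}=\sum m_i\delta_{-v_i}$, that is, if it is a sum of planes. A \emph{blow-up limit} at a point $o$ is a limit of the energy measures, rescaled about points tending to $o$ at scales $r_k$ with $\eps_k\ll r_k\ll1$.

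\begin{theoremA}
Let $(M^4,g)$ be closed and oriented, and let $\Omega\subset M$ be open. Let $\eps_k\to0$, and let $(u_k,\nabla_k)$ be smooth critical points of $E_{\eps_k}$ with uniformly bounded energy and uniformly bounded Morse index in $\Omega$. Let $V$ be a subsequential limit varifold.
\begin{enumerate}
\item Every cylindrical cone which is a blow-up limit at a point of $\Omega$ is paired.
\item Every tangent cone of $V$ at every point of $\Omega$ is a finite sum of two-planes with positive integer multiplicities. In particular, the density of $V$ is an integer everywhere in $\Omega$.
\item Suppose that, in an open subset of $\Omega$, $V$ is a finite sum of embedded $C^1$ surfaces with multiplicities, which have a common boundary curve $\Gamma$ and are otherwise disjoint. Then $V$ is a sum of smooth minimal surfaces without boundary near each point of a dense open subset of $\Gamma$.
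\end{enumerate}
\end{theoremA}

A stable solution on $M^3$ pulls back to a stable solution on $M^3\times S^1$, since the extra terms in the second variation are squares. Theorem~A therefore contains the geodesic theorem of \cite{BGH} on closed manifolds. The proof also applies to minimal surfaces.

\begin{theoremB}
Let $\Sigma_k$ be smooth, properly immersed, two-dimensional minimal surfaces in a Riemannian manifold of any dimension, with uniformly bounded area and Morse index. Then conclusions \textup{(2)} and \textup{(3)} of Theorem~A hold for every varifold limit of the $\Sigma_k$.
\end{theoremB}

Stable hypersurfaces cannot form junctions because stability bounds their total curvature \cite{SS}, and the argument of \cite{BGH} likewise bounds the curvature of vortex lines. No such bound exists for surfaces in $\R^4$. The holomorphic curves $w^2=f(z)$, with $f$ uniformly small, are stable and have bounded area, but their genus can be arbitrarily large. Our proof uses no curvature estimate.

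Its starting point is the inequality
\begin{equation*}
\int_{B_1}|X^\perp|^2\,dW\leq C\int_{B_4}\dist^2(z,\C)\,dW,
\end{equation*}
valid for every stable stationary two-varifold $W$ (Theorem~\ref{thm:tilt}). Simon \cite{Sim93} proved an estimate of this form when $W$ has a point of density at least that of $\C$. Here stability replaces that hypothesis. The test field is a dilation whose rate varies along the axis.

We then argue by contradiction from an unpaired cone of least density. Induction on the density of such cones is familiar from \cite{Wic}. The main difficulty is that the cone could change shape over the unbounded range of scales between $1$ and $\eps_k$. We show that this cannot happen along the whole axis, because each arm transmits a conserved force and the axis stays almost straight. The second fact is a square function estimate in the spirit of Jones \cite{Jon} and Naber--Valtorta \cite{NV}. Together with Badran's theorem, this gives an entire limit varifold which is close to the cone at all large scales but is not itself cylindrical.

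A quantisation estimate for the density then produces such a varifold which converges to an unpaired cone at a power rate. Finally, the tilt estimate gives a Liouville theorem which excludes it. That step combines a blow-down at well-chosen scales, as in \cite{Sim97}, with barriers of the kind used in \cite{Sav}.

\begin{remark}
Unlike in dimension three, $V$ need not be immersed. Every complex curve in a closed K\"ahler surface is the zero set of minimisers for all small $\eps$ \cite{Bra}, so branch points and multiple crossings occur. The index bound in Theorem~B cannot be dropped: there are minimal surfaces in $S^4$ converging to four half-spheres in tetrahedral position \cite{KKMS}. We do not prove that tangent cones are unique, or that $V$ is a branched minimal immersion. We also do not treat $\dim M\geq5$.
\end{remark}

\section{Preliminaries and the stability calculation}

We assume the hypotheses of Theorem~A until Section~\ref{sec:surfaces}. Fix $o\in\Omega$ and embed $M$ isometrically in some $\R^n$ with $o=0$. Write $e_k$ for the energy density, $F$ for the skew matrix of $F_{\nabla_k}$, and $S(Y,Z)=\langle\nabla_Yu_k,\nabla_Zu_k\rangle$. The stress-energy tensor $T_k=e_kg-2S-2\eps_k^2F^\top F$ is divergence-free \cite[Section 4]{PS}. Put
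\begin{equation*}
\mu_k\coloneqq\tfrac1{2\pi}e_k\,d\vol_g,\qquad P_k\coloneqq T_k/e_k,\qquad N_k\coloneqq\Id-P_k,
\end{equation*}
where $P_k$ is extended by zero on the normal spaces of $M$. Then $0\leq N_k\leq C$. Writing $\div_PZ=\tr(P\,DZ)$, we have
\begin{equation}\label{eq:stationary}
\Big|\int\div_{P_k}Z\,d\mu_k\Big|\leq C\int|Z|\,d\mu_k\qquad\text{for }Z\in C^1_c(\R^n;\R^n).
\end{equation}
We identify an integral varifold with its weight measure. Its tangent and normal projections are $P$ and $N$, and $w^\perp=Nw$. The distance to a varifold means the distance to its support. Standard facts about varifolds are in \cite{Sim83}.

\subsection{Interior estimates and blow-up limits}

Let $\mu^{p,\rho}$ be $\rho^{-2}$ times the image of $\mu$ under $z\mapsto(z-p)/\rho$. A blow-up limit at $o$ is a weak limit of measures $\mu_{k_j}^{p_j,r_j}$, where $k_j\to\infty$, $p_j\to0$, $r_j\to0$ and $\eps_{k_j}/r_j\to0$.

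\begin{theorem}[Pigati--Stern]\label{thm:PS}
There are constants $C,c>0$, independent of $k$, with the following properties.
\begin{enumerate}
\item $\mu_k(B_\rho(p))\leq C\rho^2$, $e_k\leq C\eps_k^{-2}$, and $\eps_k|F_{\nabla_k}|-\frac{1-|u_k|^2}{2\eps_k}\leq C$.
\item If $p\in M$, $\eps_k\leq\rho\leq c$ and $\mu_k(B_\rho(p))\leq c\rho^2$, then $e_k(p)\leq C\eps_k^{-2}e^{-c\rho/\eps_k}+C$.
\item Every blow-up limit $W$ is a stationary integral two-varifold, and the rescaled tensors $P_k\mu_k$ converge weakly to $P\,W$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are the monotonicity, clearing-out and decay estimates of \cite[Sections 4 and 5]{PS}. Part (3) is \cite[Theorem 1.1 and Proposition 6.4]{PS}, applied to the magnified solutions. Its proof in \cite[Section 6]{PS} is local and uses only estimates whose constants do not deteriorate under magnification.

\begin{theorem}[{Badran \cite[Theorem 1]{Bad}}]\label{thm:Badran}
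Let $(u,\nabla)$ be a stable solution on $\R^4$ with $\eps=1$ and $\int_{B_R}e_1\leq CR^2$ for $R\geq1$. Then, for some constant orthogonal complex structure $\mathcal J$, the form $F_\nabla$ is of type $(1,1)$ and $\nabla_{\mathcal JY}u=i\nabla_Yu$ for all $Y$.
\end{theorem}

In that case $S$ and $F^\top F$, and hence the stress-energy tensor, commute with $\mathcal J$.

Let $\V$ be the class of blow-up limits at $o$ for which the solutions are stable in $M\cap B_{R_jr_j}(p_j)$, for some $R_j\to\infty$. By diagonal arguments, $\V$ is compact and closed under translations and dilations. The same is true of the class of all blow-up limits at $o$, which contains the tangent cones of $V$ at $o$.

\begin{lemma}\label{lem:index}
Every cylindrical cone which is a blow-up limit at $o$ belongs to $\V$.
\end{lemma}
\begin{proof}
Let $I$ bound the index and let $X$ span the axis. If $R_j\to\infty$ slowly enough, the rescalings at scale $r_j$ about each of the points $p_j+3lR_jr_jX$, $0\leq l\leq I$, converge to the same cone. The balls of radius $R_jr_j$ about these points are disjoint, so the solution is stable in one of them.
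\end{proof}

\subsection{Monotonicity identities}

Fix a smooth $\phi$ on $[0,\infty)$ with $\phi'<0$ on $[0,1)$, $\phi=0$ on $[1,\infty)$ and $\int_{\R^2}\phi(|z|^2)\,dz=1$. With $z$ denoting position relative to $p$, and $\phi$ evaluated at $|z|^2/\rho^2$, define
\begin{gather*}
\Theta(p,\rho)\coloneqq\rho^{-2}\int\phi\,d\mu,\qquad b(p,\rho)\coloneqq\rho^{-2}\int z\,\phi\,d\mu,\\
\E(p,\rho)\coloneqq\rho^{-4}\int_{B_\rho(p)}\langle Nz,z\rangle\,d\mu.
\end{gather*}
Theorem~\ref{thm:PS}(1) gives $(\tr P_k-2)e_k\geq-C\sqrt{e_k}$. Testing \eqref{eq:stationary} with $z\phi$ therefore gives $\rho\,\partial_\rho\Theta\geq c\,\E(p,\rho/2)-\delta\rho$, where $\delta=Cr$ for $\mu_k$ rescaled at scale $r$, and $\delta=0$ for a stationary varifold. In particular $\Theta(p,\rho)+\delta\rho$ is nondecreasing, and
\begin{equation}\label{eq:mono}
\E(p,\rho)\leq C\big(\Theta(p,4\rho)-\Theta(p,2\rho)+2\delta\rho\big).
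\end{equation}
For $W\in\V$, the limit $\Theta_W(\infty)$ of $\Theta(p,\rho)$ as $\rho\to\infty$ does not depend on $p$. If it is attained at some $(p,\rho)$, then $W$ is a cone with vertex $p$. A nonzero cone with two vertices is a translate of a cylindrical cone.

We measure closeness by
\begin{equation*}
\dd(\mu,\mu')\coloneqq\sup\Big\{\int f\,d(\mu-\mu'):f\in C^1_c(B_4),\ |df|\leq1\Big\}.
\end{equation*}
The mass bound gives $\dd(\mu^{p,\rho},\mu^{p',\rho})\leq C|p-p'|/\rho$.

\begin{lemma}
For $W\in\V$, $\rho<\rho'$ and $w\in\R^n$,
\begin{gather}
\dd(W^{p,\rho},W^{p,\rho'})\leq C\int_\rho^{\rho'}\E(p,4t)^{1/2}\,\frac{dt}t,\label{eq:drift}\\
|\partial_\rho b(p,\rho)|\leq C\,\E(p,\rho),\label{eq:bary}\\
\partial_wb(p,\rho)=-\rho^{-2}\int\big(\phi\,w^\perp+2\rho^{-2}\phi'\langle z^\perp,w^\perp\rangle z\big)\,dW.\label{eq:bary2}
\end{gather}
\end{lemma}
\begin{proof}
Stationarity for the field $zf(z/t)$ gives
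\begin{equation*}
t\,\partial_t\int f\,dW^{p,t}=-\int\langle\nabla f,z^\perp\rangle\,dW^{p,t},
\end{equation*}
which implies \eqref{eq:drift}. Let $\Phi'=\phi$, with $\Phi=0$ on $[1,\infty)$, and let $a\in\R^n$. The field $\langle a,z\rangle\phi z-\frac12\rho^2\Phi a$ gives $\partial_\rho b=-2\rho^{-5}\int\phi'|z^\perp|^2z\,dW$, hence \eqref{eq:bary}. For \eqref{eq:bary2}, differentiate $b$ in $p$ and use the field $\langle a,z\rangle\phi w$.
\end{proof}

\subsection{Stability and inner variations}

The integrand of the second variation of area is
\begin{equation*}
\Q(A,P)\coloneqq|NAP|^2+(\tr PA)^2-\tr(PAPA).
\end{equation*}
It depends on $A$ only through $AP$. Second inner variations were used in \cite{Le,Gas} for the Allen--Cahn energy and in \cite{MK} for \eqref{eq:energy}. We need a version which assumes no regularity of the limit. We obtain it by relaxing normal derivatives, as in \cite{BBS}.

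\begin{lemma}\label{lem:stable}
If $W\in\V$ and $Z\in C^1_c(\R^n;\R^n)$, then $\int\Q(DZ,P)\,dW\geq0$.
\end{lemma}
\begin{proof}
The support of $W$ lies in a translate of $T_oM=\R^4$. Components of $Z$ normal to $\R^4$ only increase $\Q$, so we may take $Z\in C_c^\infty(\R^4;\R^4)$ and work in magnified normal coordinates. The metrics converge smoothly to the Euclidean one, so they contribute $o(1)$ below.

Push the solution forward by $z\mapsto z+tZ$, and let $A=DZ$. With $G=(\Id+tA)^{-1}(\Id+tA)^{-\top}$, the new energy density is
\begin{equation*}
\Big(\tr(GS)+\frac{\eps^2}2\tr(F^\top GFG)+\frac{(1-|u|^2)^2}{4\eps^2}\Big)\det(\Id+tA).
\end{equation*}
Its second derivative at $t=0$ is
\begin{multline*}
e_k\big[(\tr A)^2-\tr A^2-2\tr A\tr(AN_k)+2\tr(A^2N_k)+\tr(AA^\top N_k)\big]\\
+\eps^2\tr\big(F^\top(A+A^\top)F(A+A^\top)\big).
\end{multline*}
Each summand of the last term contains $AF$ or its transpose. Since $2\eps^2F^\top F\leq e_kN_k$, that term is at most $Ce_k|A|\tr(AN_kA^\top)^{1/2}$. With $N$ in place of $N_k$, the bracket equals $\Q(A,P)+O(|A||AN|)$. Stability and Theorem~\ref{thm:PS}(3) give
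\begin{equation}\label{eq:prestable}
\int\Q(DZ,P)\,dW+C\|DZ\|_{L^2(W)}\|DZ\,N\|_{L^2(W)}\geq0,
\end{equation}
and this extends to $Z\in C^1_c$.

Given $\delta>0$, choose finitely many disjoint compact sets $K_l$ which carry all but $\delta$ of the mass of $W$ near $\spt Z$, and such that $K_l$ lies in a $C^1$ graph of slope at most $\delta$. Let $\pi_l$ be the vertical projection onto that graph. For small $s$, let $\zeta_l$ equal one near $K_l$, be supported within distance $s$ of $K_l$, and satisfy $|d\zeta_l|\leq C/s$. The field
\begin{equation*}
\tilde Z=Z+\sum_l\zeta_l\,(Z\circ\pi_l-Z)
\end{equation*}
satisfies $|D\tilde Z|\leq C\sup|DZ|$, and $D\tilde Z=DZ\,P+O(\delta)$ holds $W$-almost everywhere on each $K_l$. Apply \eqref{eq:prestable} to $\tilde Z$ and let $\delta\to0$.
\end{proof}

\section{The tilt and density bounds}

Given a unit vector $X$, we write $z=yX+x=(y,x)$ with $x\perp X$, and $s=|x|$. For a two-plane $P$ one has
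\begin{equation}\label{eq:algebra}
\div_Px=1+|X^\perp|^2,\qquad\langle PX,x\rangle=-\langle X^\perp,x^\perp\rangle,\qquad|Px|^2=s^2-|x^\perp|^2.
\end{equation}

\begin{theorem}[Tilt estimate]\label{thm:tilt}
Let $\C$ be a cylindrical cone with axis $\R X$. There is $C=C(\C)$ such that, for all $W\in\V$, $p\in\R X$ and $\rho>0$,
\begin{equation*}
\rho^{-2}\int_{B_\rho(p)}|X^\perp|^2\,dW+\E(p,\rho)\leq C\rho^{-4}\int_{B_{4\rho}(p)}\dist^2(z,\C)\,dW.
\end{equation*}
\end{theorem}
\begin{proof}
Take $p=0$ and $\rho=1$. We first show, following \cite{Sim93}, that stationarity gives
\begin{equation}\label{eq:cacc}
\int_{B_3}\big(|x^\perp|^2+s^2|X^\perp|^2\big)\,dW\leq C\int_{B_4}\dist^2(z,\C)\,dW.
\end{equation}
In a thin wedge about $H_i$, let $w$ be the component of $z$ normal to $H_i$, and put $\tau=|X^\perp|^2+|v_i^\perp|^2$. Let $f(x)$ be two-homogeneous, smooth for $x\neq0$, and equal to $\frac12|w|^2$ in each wedge. Let $\zeta\in C_c^\infty(B_4)$ equal one on $B_3$. In the wedges $|Pw|\leq\sqrt\tau|w|$, so
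\begin{equation*}
\div_P(\zeta^2s^2\nabla f)\geq\tfrac12\zeta^2s^2\tau-C|w|^2,\qquad|x^\perp|^2\leq2s^2\tau+2|w|^2.
\end{equation*}
Outside the wedges, this divergence and the integrand on the left of \eqref{eq:cacc} are $O(s^2)=O(\dist^2(z,\C))$. This proves \eqref{eq:cacc}.

Now let $f\in C_c^\infty(-2,2)$ satisfy $f'=1$ on $[-1,1]$. Let $\psi(s)$ be smooth, equal to one for $s\leq1$ and to zero for $s\geq2$. Consider the planar fields
\begin{equation*}
\xi=(\xi^y,\xi^s)=\psi(s)\big(f(y),sf'(y)\big),\qquad\eta=2\big(-\xi^s\partial_s\xi^y,\ \xi^s\partial_y\xi^y\big),
\end{equation*}
which satisfy $\div\eta=2\det D\xi$. Lift them to $Z=\xi^yX+\xi^sx/s$ and $Y=\eta^yX+\eta^sx/s$. By Lemma~\ref{lem:stable} and stationarity,
\begin{equation}\label{eq:test}
\int\big(\Q(DZ,P)-\div_PY\big)\,dW\geq0.
\end{equation}

Where $s\leq1$ we have $DZ=f'\Id+f''x\otimes X$ and $Y=2f'^2x$. Hence
\begin{align*}
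\Q(DZ,P)&=2f'^2+2f'f''\langle PX,x\rangle+f''^2|x^\perp|^2|PX|^2,\\
\div_PY&=2f'^2(1+|X^\perp|^2)+4f'f''\langle PX,x\rangle.
\end{align*}
By \eqref{eq:algebra}, the integrand in \eqref{eq:test} is at most $-f'^2|X^\perp|^2+2f''^2|x^\perp|^2$ there.

Where $1\leq s\leq2$, let $P_0$ be the plane spanned by $X$ and $x$. At $P=P_0$ the integrand equals $2\det D\xi-\div\eta=0$. Both $DZ$ and $DY$ commute with the reflection $2P_0-\Id$, which acts as $-1$ on the tangent space of the Grassmannian at $P_0$. The integrand is thus also critical at $P_0$, and so it is $O(|P-P_0|^2)=O(|x^\perp|^2+s^2|X^\perp|^2)$.

Therefore \eqref{eq:test} and \eqref{eq:cacc} bound $\int_{B_1}|X^\perp|^2\,dW$. Finally, $|z^\perp|\leq|x^\perp|+|X^\perp|$ in $B_1$.
\end{proof}

The next estimate uses integrality but not stability. It is a quantitative constancy theorem in the spirit of Allard \cite{All}.

\begin{lemma}[Quantisation of the density]\label{lem:quant}
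For every stationary integral two-varifold $W$ and every unit vector $X$,
\begin{equation*}
\dist\big(\Theta(0,1),\tfrac12\Z\big)\leq CE,\qquad E\coloneqq\int_{B_4}\big(|X^\perp|^2+|z^\perp|^2\big)\,dW.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\nu$ be the image of $W$ under $z\mapsto(y,s)$. A smooth function on $(-2,2)^2$ which is compactly supported, even in $s$, and has integral zero can be written as $\partial_ya_1+\partial_s(sa_2)$, with $a_1,a_2$ smooth, compactly supported and even in $s$. By \eqref{eq:algebra}, this function equals $\div_P(a_1X+a_2x)$ up to $O(|X^\perp|^2+|x^\perp|^2)$. So there is a number $\bar n$ such that
\begin{equation}\label{eq:const}
\Big|\int f\,d\nu-\bar n\int_{s>0}f\,dy\,ds\Big|\leq C_fE
\end{equation}
for all smooth even $f$ compactly supported in $(-2,2)^2$, with $C_f$ controlled by a $C^l$ norm of $f$. In particular $\Theta(0,1)=\frac12\bar n+O(E)$. It remains to show that $\bar n$ is within $CE$ of an integer.

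On $U=(-1,1)\times(\frac12,\frac32)$, the tangential Jacobian of $z\mapsto(y,s)$ is $1+O(|X^\perp|^2+|x^\perp|^2)$. By the area formula there is an integer-valued function $\mathbf n$ with $|\nu-\mathbf n\,dy\,ds|(U)\leq CE$. Testing stationarity with the lift of $\xi\in C_c^1(U;\R^2)$ gives
\begin{equation*}
\int\mathbf n\div\xi\,dy\,ds=\int D\xi:d\Lambda+\int\xi\cdot d\Lambda',
\end{equation*}
where the measures $\Lambda,\Lambda'$ do not depend on $\xi$ and have mass at most $CE$.

Let $\varrho_t$ be a radial mollifier. For $t<\frac18$, let $\xi_t$ be the compactly supported radial solution of $\div\xi_t=\varrho_t-\varrho_{1/8}$. Then $\|\xi_t\|_{L^1}\leq C$, and the $D\xi_t$ are Calder\'on--Zygmund kernels uniformly in $t$. Use translates of $\xi_t$ in the last identity, apply the weak $(1,1)$ inequality \cite[Chapter II]{Ste}, and let $t\to0$. We get
\begin{equation*}
\big|\{|\mathbf n-\mathbf n*\varrho_{1/8}|>\lambda\}\cap B_{1/4}((0,1))\big|\leq CE/\lambda\qquad\text{for all }\lambda>0.
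\end{equation*}
On this disc $\mathbf n*\varrho_{1/8}=\bar n+O(E)$ by \eqref{eq:const}. Hence $|\mathbf n-\bar n|\leq CE$ at some point.
\end{proof}

\section{Geometric consequences}

Suppose, for contradiction, that $\V$ contains an unpaired cylindrical cone. Densities of cylindrical cones are half-integers, so there is a least density $\Theta_0$ of such a cone. Among the unpaired cones in $\V$ of density $\Theta_0$, fix one, $\C$, with the largest number of arms. We use the notation \eqref{eq:cone}, and constants may now depend on $\C$. This assumption has the following three consequences.

\begin{proposition}[Existence of a neck]\label{prop:neck}
For every $\theta'>0$ there is $W\in\V$, not a translate of a cylindrical cone, such that $\Theta_W(\infty)\leq\Theta_0$ and $\dd(W^{0,\rho},\C)\leq\theta'$ for all $\rho\geq1$.
\end{proposition}

\begin{proposition}[Decay]\label{prop:decay}
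There are an unpaired cylindrical cone $\C'\in\V$ of density $\Theta_0$, a number $\beta\in(0,1)$, and $W\in\V$, not a translate of $\C'$, such that
\begin{equation}\label{eq:growth}
\lim_{\rho\to\infty}W^{0,\rho}=\C',\qquad\dist(z,\C')\leq C(1+|z|)^\beta\quad\text{on }\spt W.
\end{equation}
\end{proposition}

\begin{proposition}[Liouville theorem]\label{prop:liouville}
Let $\C'\in\V$ be an unpaired cylindrical cone of density $\Theta_0$. If $W\in\V$ satisfies \eqref{eq:growth} for some $\beta\in(0,1)$, then $W$ is a translate of $\C'$.
\end{proposition}

We first deduce the main result.

\begin{proof}[Proof of Theorem A]
Propositions~\ref{prop:decay} and \ref{prop:liouville} contradict each other. So every cylindrical cone in $\V$ is paired, and (1) follows from Lemma~\ref{lem:index}.

The link of a tangent cone of $V$ at $o$ is a stationary integral one-varifold in $S^3$, hence a finite geodesic network \cite{AA}. Blowing up the cone at a vertex of its link gives a cylindrical blow-up limit, which is paired by (1). Thus the arcs of the link continue through every vertex with the same multiplicities. The link is then a sum of great circles, which proves (2).

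For (3), list the surfaces with repetition according to multiplicity. By (2), at each point of $\Gamma$ they can be grouped in pairs with opposite conormals. Each of the finitely many pairings is valid on a closed subset of $\Gamma$, and the interiors of these sets have dense union. Near a point of such an interior, each pair forms a stationary $C^1$ surface. It is smooth by Allard's regularity theorem.
\end{proof}

\subsection{Choice of constants}

Since $\C$ is unpaired, it is not a multiple of a plane. Hence $\Theta_\C(p,1)=\Theta_0$ only for $p$ on the axis, and $\int_{B_1}N\,d\C$ is positive definite on the orthogonal complement of $X$. By compactness we can fix $\sigma\in(0,\frac1{10})$, and then $\theta>0$, with the following properties.
\begin{enumerate}
\item[(a)] Every cylindrical cone in $\V$ within $\dd$-distance $\theta$ of $\C$ is unpaired and has density $\Theta_0$. Its axis is close to $\R X$, and it has exactly $q$ arms, close to the $H_i$, with multiplicities $m_i$.
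\item[(b)] No $W\in\V$ with $\dd(W,\C)\leq\theta$ has almost all of its tangent planes invariant under one orthogonal complex structure of $T_oM$.
\item[(c)] If $W\in\V$ and $\dd(W,\C)\leq\theta$, then $\int_{B_1}|w^\perp|^2\,dW\geq c|w|^2$ for all $w\perp X$.
\item[(d)] Let $\dd(\mu,\C)\leq\theta$ and $p=(y,x)\in\overline B_2$. If $\Theta(p,1)\geq\Theta_0-\theta$, then $|x|\leq\sigma$. If $|x|\leq2\sigma$, then $\Theta(p,1)>\Theta_0-\frac18$.
\end{enumerate}
For (a), note that sums of planes form a closed set, that densities are half-integers, and that the maximality of $q$ prevents an arm from splitting. For (b), note that $\mathcal JX$ cannot be tangent to all the arms of $\C$.

We record two consequences. Suppose that $\dd(\mu^{p,t},\C)\leq\theta$ and $\Theta(p',t)\geq\Theta_0-\theta$, where $t=\max\{\rho,|p'-p|\}$. Then (d) gives
\begin{equation}\label{eq:location}
|x'-x|\leq2\sigma\max\{\rho,|y'-y|\}.
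\end{equation}
Next, suppose that (c) holds for $\mu^{p,\rho}$. Let $p_1,p_2,p_3\in\overline B_{2\rho}(p)$, and let $w=\sum c_jp_j$ be orthogonal to $X$, where $\sum c_j=0$. Since $w=-\sum c_j(z-p_j)$ for every $z$,
\begin{equation}\label{eq:twopoint}
|w|^2\leq C\rho^2\sum_jc_j^2\,\E(p_j,3\rho).
\end{equation}

\subsection{Existence of a neck}

\begin{proof}[Proof of Proposition \ref{prop:neck}]
Suppose that the statement fails for some $\theta'$, which we may assume is at most $\theta$. Take rescaled solutions, stable in expanding balls, which converge to $\C$. We keep the notation $\mu_k,\eps_k$ for them. The constant in \eqref{eq:stationary}, the number $\delta$ in \eqref{eq:mono}, and the additive constant in Theorem~\ref{thm:PS}(2) now tend to zero. By monotonicity, $\Theta(p,\rho)\leq\Theta_0+o(1)$ for bounded $p$ and $\rho$.

\step{Step 1: stopping scales.}
Call $(p,r)$ \emph{admissible} if $p=(y,x)$ with $|y|\leq2$ and $|x|\leq1$, if $0<r\leq10$, and if $\dd(\mu_k^{p,\rho},\C)\leq\theta'$ for all $\rho\in[r,10]$.

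If $(p_k,r_k)$ is admissible, then $\eps_k/r_k\to0$. Otherwise $(p_k,K\eps_k)$ is admissible along a subsequence, for a fixed $K$. Rescaled about $p_k$ at scale $\eps_k$, the solutions subconverge smoothly, modulo gauge, to an entire stable solution of quadratic energy growth. By Theorem~\ref{thm:Badran}, its stress-energy tensor commutes with a complex structure. A blow-down of it belongs to $\V$ and contradicts (b).

Consequently $\mu_k^{p_k,r_k}$ subconverges to some $W\in\V$. If $r_k\not\to0$, then $W$ is a translate of $\C$. If $r_k\to0$, then $\Theta_W(\infty)\leq\Theta_0$ and $\dd(W^{0,\rho},\C)\leq\theta'$ for all $\rho\geq1$. By our assumption, $W$ is in both cases a translate of a cylindrical cone within $\theta'$ of $\C$.

For $|y|\leq2$, let $r^0(y)$ be the least $r$ such that $((y,x),r)$ is admissible for some $x$. Then $\sup r^0\to0$. Let $p(y)=(y,x(y))$ maximise $\Theta(\cdot,r^0(y)/2)$ over $\{y\}\times\{|x|\leq2\}$. The axes of the limit cones above cross this slice, so the maximum is $\Theta_0+o(1)$, uniformly in $y$. Monotonicity then gives $x(y)\to0$ uniformly.

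The pair $(p(y),r^0(y)/2)$ is not admissible. So there is a largest $r(y)\in[r^0(y)/2,10]$ with $\dd(\mu_k^{p(y),r(y)},\C)=\theta'$. The pair $(p(y),r(y))$ is admissible, and
\begin{equation}\label{eq:stop}
\sup r\to0,\qquad\inf r/\eps_k\to\infty,\qquad\Theta(p(y),\rho)=\Theta_0+o(1)\ \text{ for }r(y)\leq\rho\leq100.
\end{equation}
Together with \eqref{eq:location}, this gives the following.
\begin{itemize}
\item[$(*)$] If $r(y_k)\leq\rho_k\leq10$, then $\mu_k^{p(y_k),\rho_k}$ subconverges, together with its stress tensor, to a cylindrical cone within $\theta'$ of $\C$. The distance is exactly $\theta'$ if $\rho_k/r(y_k)$ is bounded. If $|y_k'-y_k|+r(y_k')=O(\rho_k)$, then the rescaled points $p(y_k')$ subconverge to a point of the axis of that cone.
\end{itemize}
In particular, \eqref{eq:twopoint} applies to $\mu_k$ at these points and scales when $k$ is large.

\step{Step 2: the axis is almost straight.}
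Fix $L\geq1$. Below, $o(1)$ refers to $k\to\infty$ with $L$ fixed, and constants do not depend on $L$. For $\tau\in[0,\frac12]$, consider the closed dyadic subintervals $J$ of $J_0=[\tau-1,\tau+1]$. Call $J$ \emph{stopped} if $\sup_Jr>|J|/L$. The maximal stopped intervals, denoted by $K$, form a finite partition of $J_0$, and their lengths are $o(1)$.

Put $\rho_K=2|K|/L$. Then $r\leq\rho_K$ on $K$, and $r(y_K)>\rho_K/2$ for some $y_K\in K$. By $(*)$, the measure $\mu_k^{p(y_K),\rho_K}$ and its stress tensor are $o(1)$-close, on any fixed ball, to those of a cylindrical cone $\C_K\in\V$ with
\begin{equation}\label{eq:far}
\dd(\C_K,\C)=\theta'.
\end{equation}
Let $\kappa\colon J_0\to\{X\}^\perp$ be affine on each $K$ and agree with $x(\cdot)$ at the endpoints of $K$. By $(*)$, its slope $s_K$ on $K$ differs by $o(1)$ from the slope of the axis of $\C_K$, and $|\kappa-x(\cdot)|=o(\rho_K)$ on $K$. We claim that, for a suitable $\tau$,
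\begin{equation}\label{eq:straight}
\sum_K|K|\,|s_K|^2=o(1).
\end{equation}

Let $J$ strictly contain some $K$. Denote its endpoints by $e_\pm$ and its midpoint by $e_0$, and put $w_J=p(e_+)+p(e_-)-2p(e_0)$. Then $w_J\perp X$, and $r\leq|J|$ on $J$. The slope of the chord over $J$ is the mean of the slopes over its two halves, and the slope over $J_0$ is $o(1)$. Hence, by \eqref{eq:location} and \eqref{eq:twopoint},
\begin{equation*}
\sum_K|K|\,|s_K|^2=o(1)+\sum_J\frac{|w_J|^2}{|J|}\leq o(1)+C\sum_J|J|\sum_{e\in\{e_\pm,e_0\}}\E(p(e),3|J|).
\end{equation*}
Average over $\tau\in2^{-l_0}\Z\cap[0,\frac12]$, where $2^{-l_0}<\frac14\inf r$. A given grid point is an endpoint or midpoint of an interval of length $2^{-l}$ for at most $C2^l$ values of $\tau$. So the average of the last sum is at most
\begin{equation*}
C\sup_{|e|\leq2}\ \sum_{r(e)\leq2^{-l}\leq2}\E(p(e),3\cdot2^{-l}).
\end{equation*}
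This is $o(1)$ by \eqref{eq:mono} and \eqref{eq:stop}, which proves \eqref{eq:straight}.

\step{Step 3: conservation of force along an arm.}
The function $\tilde r(y)=\max_K(\rho_K-\dist(y,K))$ is $1$-Lipschitz and satisfies $\tilde r\geq r$ on $J_0$. Fix an arm $H_i$ and choose three smooth cutoffs:
\begin{itemize}
\item $0\leq\chi\in C_c^\infty(-\frac12,\frac12)$, with $\int\chi=1$;
\item $\zeta$, equal to zero on $[0,1]$ and to one on $[2,\infty)$;
\item $\omega$, zero-homogeneous on $\{X\}^\perp$, equal to one near $v_i$ and to zero near the other $v_j$.
\end{itemize}
By (a), we may assume that these neighbourhoods contain, with room to spare, the directions in which the arms of all the cones in $(*)$ meet $\{X\}^\perp$. Test \eqref{eq:stationary} with the Lipschitz field
\begin{equation*}
Z=\chi(y)\,\big(1-\zeta(|x|)\big)\,\omega(x-\kappa(y))\,\zeta\Big(\frac{|x-\kappa(y)|}{\tilde r(y)}\Big)\,v_i.
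\end{equation*}
The first variation is $o(1)$. We evaluate the terms coming from the four factors.

Since $\mu_k\to\C$, $\kappa\to0$ and $\tilde r\to0$, the derivative of the first factor contributes $o(1)$, and that of the second contributes $-m_i+o(1)$.

Suppose that the derivative of the third factor contributes at $z$, and put $\rho=|x-\kappa(y)|\in[\tilde r(y),3]$. Then $(*)$ gives $\mu_k(B_{c\rho}(z))=o(\rho^2)$. By Theorem~\ref{thm:PS}(2) and \eqref{eq:stop}, the total contribution is at most
\begin{equation*}
C\int_{\frac12\inf r}^{6}\big(\eps_k^{-2}e^{-c\rho/\eps_k}+o(1)\big)\rho\,d\rho=o(1).
\end{equation*}

The derivative of the fourth factor is $O(1/\tilde r)$ and is supported where $|x-\kappa|\leq2\tilde r$. We first replace $\tilde r$ by $\rho_K$ over each $K$. They differ on the set $\mathcal A=\bigcup_K\{y\in K:\tilde r(y)>\rho_K\}$. If $y\in\mathcal A$ and $K'$ attains the maximum defining $\tilde r(y)$, then $(y-\tilde r(y),y+\tilde r(y))$ lies within distance $\rho_{K'}$ of an endpoint of $K'$. Since $\sum\rho_K=4/L$, the mass bound and a covering argument show that $\mathcal A$ contributes $O(1/L)$. Each $\mathcal A\cap K$ consists of at most two intervals, so the corresponding integrals with $\rho_K$ in place of $\tilde r$ add up to at most $C\sum(|\mathcal A\cap K|+\rho_K)=O(1/L)$.

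Let $n_{K,i}$ be the unit vector in the $i$th arm of $\C_K$ which is orthogonal to its axis. On that arm, the limit of the fourth factor is constant in the direction of the axis and increases from $0$ to $1$. So the integral over $\{y\in K\}$ equals
\begin{equation*}
m_i\,\chi(y_K)\,\langle v_i,n_{K,i}\rangle\sqrt{1+|s_K|^2}\,|K|+o(|K|).
\end{equation*}

Add the four contributions, use \eqref{eq:straight} and $\sum\chi(y_K)|K|=1+o(1)$, and sum over $i$. This gives
\begin{equation*}
\sum_K\chi(y_K)|K|\Big(|s_K|^2+\sum_i\big(1-\langle v_i,n_{K,i}\rangle\big)\Big)\leq\frac CL+o(1).
\end{equation*}
By (a) and \eqref{eq:far}, for large $k$ every bracket is at least a positive constant independent of $L$. Taking $L$ large gives a contradiction.
\end{proof}

\subsection{Decay at infinity}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Let $W_j$ be given by Proposition~\ref{prop:neck} with $\theta'=1/j$. We will choose $\alpha\in(0,1)$, then $\eta\in(0,\theta]$, and then take $j$ large. Write $\br y=1+|y|$, and for $W_j$ define
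\begin{equation*}
D(y,\rho)\coloneqq\Theta_0-\max_{|x|\leq\br y}\Theta((y,x),\rho),\qquad M_j\coloneqq\sup_{y\in\R,\ 0<\rho\leq\br y}\Big(\frac\rho{\br y}\Big)^\alpha D(y,\rho).
\end{equation*}
Let $p(y,\rho)$ attain the maximum. The function $D$ is continuous, lies in $[0,\Theta_0]$, and is nonincreasing in $\rho$. By \eqref{eq:mono},
\begin{equation}\label{eq:ED}
\E(p(y,\rho),t)\leq CD(y,\rho)\qquad\text{for }t\geq\rho.
\end{equation}
We have $M_j>0$, since otherwise $W_j$ would be a cone with two vertices. Also $M_j\to0$, because $W_j^{(y,0),t}\to\C$ uniformly in $y$ and in $t\geq\epsilon\br y$, for each $\epsilon>0$. Put $r(y)=(M_j/\eta)^{1/\alpha}\br y$, so that
\begin{equation}\label{eq:Dbound}
D(y,\rho)\leq\eta\,(r(y)/\rho)^\alpha\qquad\text{for }\rho\leq\br y.
\end{equation}

\step{Step 1: the cone does not drift.}
We claim that, for $r(y)\leq\rho\leq\br y$,
\begin{equation}\label{eq:nodrift}
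\Delta(\rho)\coloneqq\sup_{t\geq\rho}\dd\big(W_j^{p(y,\rho),t},\C\big)\leq\theta.
\end{equation}
For $\rho\geq\br y/2$ we have $\Delta(\rho)\to0$ as $j\to\infty$, uniformly in $y$. Suppose that $r(y)\leq\rho\leq\br y/2$ and $\Delta(2\rho)\leq\theta$. Then \eqref{eq:location}, \eqref{eq:twopoint} and \eqref{eq:ED} give
\begin{equation}\label{eq:centres}
|p(y,\rho)-p(y,2\rho)|\leq C\rho\,D(y,\rho)^{1/2}.
\end{equation}
With \eqref{eq:drift}, this yields $\Delta(\rho)\leq\Delta(2\rho)+CD(y,\rho)^{1/2}$. By \eqref{eq:Dbound}, these increments add up to at most $C_\alpha\sqrt\eta$. Choosing $\eta$ with $C_\alpha\sqrt\eta\leq\theta/2$ proves \eqref{eq:nodrift} by induction.

\step{Step 2: improvement of \eqref{eq:Dbound}.}
We claim that, for $2r(y)\leq t\leq\br y/8$,
\begin{equation}\label{eq:loj}
D(y,32t)\leq\frac{C_1}t\int_{y-t}^{y+t}\big(D(y',t)-D(y',32t)\big)\,dy',
\end{equation}
with $C_1$ independent of $\alpha$ and $\eta$.

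Take $y_\pm$ with $\pm(y_\pm-y)\in[t/2,t]$, and let $p_\pm=p(y_\pm,t)$. Let $\tilde p=(y,\tilde x)$ lie on the segment $[p_-,p_+]$, and let $\tilde X$ be the unit direction of this segment. By \eqref{eq:nodrift} and \eqref{eq:location}, $\tilde p$ is within $2\sigma t$ of $p(y,t)$, and $|\tilde x|\leq\br y$. By (d), $\Theta_0$ is the half-integer nearest to $\Theta(\tilde p,t)$.

Both $z-\tilde p$ and $t\tilde X$ are linear combinations of $z-p_+$ and $z-p_-$ with bounded coefficients. Lemma~\ref{lem:quant}, applied to $W_j^{\tilde p,t}$ and $\tilde X$, and \eqref{eq:mono} therefore give
\begin{equation*}
D(y,32t)\leq\Theta_0-\Theta(\tilde p,t)\leq C\sum_\pm\E(p_\pm,8t)\leq C\sum_\pm\big(D(y_\pm,t)-D(y_\pm,32t)\big).
\end{equation*}
Averaging over $y_\pm$ proves \eqref{eq:loj}.

Let $\lambda=2C_1/(1+2C_1)$. Choose $\alpha$ with $32^\alpha\lambda<1$, and then $l$ with $8C_1\lambda^{l-1}32^{l\alpha}\leq\frac12$. Suppose that $4\cdot32^lr(y)\leq\rho\leq\br y$. For $1\leq i\leq l$ put
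\begin{equation*}
t_i=32^{-i}\rho,\qquad a_i=\int_{|y'-y|\leq t_1+\dots+t_i}D(y',t_i)\,dy'.
\end{equation*}
Integrating \eqref{eq:loj} gives $a_{i-1}\leq2C_1(a_i-a_{i-1})$, that is, $a_{i-1}\leq\lambda a_i$. Also $D(y,\rho)\leq C_1a_1/t_1$ by \eqref{eq:loj}, and $a_l\leq8t_132^{l\alpha}\eta(r(y)/\rho)^\alpha$ by \eqref{eq:Dbound}. Hence
\begin{equation}\label{eq:improved}
D(y,\rho)\leq\tfrac12\eta\,(r(y)/\rho)^\alpha.
\end{equation}

\step{Step 3: blow-up.}
By the definition of $M_j$, there are $y_j$ and $\rho_j\leq\br{y_j}$ with $D(y_j,\rho_j)\geq\frac34\eta(r_j/\rho_j)^\alpha$, where $r_j=r(y_j)$. By \eqref{eq:improved} and $D\leq\Theta_0$, the ratios $\rho_j/r_j$ subconverge to some $\rho_*\in(0,\infty)$. Let $W\in\V$ be a subsequential limit of $W_j^{p(y_j,r_j),r_j}$. Then $\Theta_W(\infty)\leq\Theta_0$, and
\begin{equation}\label{eq:gap}
\Theta_W((0,x),\rho_*)<\Theta_0\qquad\text{for all }x.
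\end{equation}

Since $\br{y_j}/r_j\to\infty$, \eqref{eq:Dbound} and the sum of \eqref{eq:centres} over dyadic scales give $\Theta_0-\Theta_W(0,\rho)\leq C\rho^{-\alpha/2}$ for $\rho\geq1$. By \eqref{eq:mono} and \eqref{eq:drift}, there is a cone $\C'\in\V$ of density $\Theta_0$ with
\begin{equation*}
\dd(W^{0,\rho},\C')\leq C\rho^{-\alpha/4},
\end{equation*}
and $\dd(\C',\C)\leq\theta$ by \eqref{eq:nodrift}.

The points $p(y_j+\rho r_j,\rho r_j)$ give, in the limit, points $p_\rho=(\rho,x_\rho)$ with $|x_\rho|\leq\rho$ and $\Theta_W(p_\rho,\rho)\geq\Theta_0-\eta\rho^{-\alpha}$. Letting $\rho\to\infty$, we see that $\C'$ has a second vertex. So it is cylindrical, and it is unpaired by (a). Its axis is transverse to $\{y=0\}$, so \eqref{eq:gap} shows that $W$ is not a translate of $\C'$.

Finally, let $z\in\spt W$, with $|z|=\rho\geq1$ and $\dist(z,\C')=\delta\rho$. The lower density bound gives $\dd(W^{0,\rho},\C')\geq c\delta^3$. Thus \eqref{eq:growth} holds with $\beta=1-\alpha/12$.
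\end{proof}

\subsection{The Liouville theorem}

In this subsection we write $\C$ for $\C'$, and use the notation \eqref{eq:cone} for this cone. The minimality of $\Theta_0$ enters through the following lemma.

\begin{lemma}\label{lem:cylinder}
If $W\in\V$ has blow-down $\C$ and $X^\perp=0$ almost everywhere on $W$, then $W$ is a translate of $\C$.
\end{lemma}
\begin{proof}
By stationarity, $W$ is the product of $\R X$ with a stationary integral one-varifold, which is a locally finite network of segments \cite{AA}. If some point has density $\Theta_0$, then $W$ is a cone with that vertex and we are done. Otherwise all tangent cones of $W$ are cylindrical cones in $\V$ of density less than $\Theta_0$, and so they are paired. The network is then a finite sum of complete lines. Its blow-down is paired, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:liouville}]
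Suppose that $W$ is not a translate of $\C$. For a small constant $c_0$ and large $R$, let
\begin{equation*}
h(R)\coloneqq\min_{a\perp X,\ |a|\leq c_0R}\ \sup_{\spt W\cap B_R}\dist(\cdot,\C+a),
\end{equation*}
with minimiser $a_R$. Then $h(R)\leq CR^\beta$, and $h(R)>0$ for large $R$ by Lemma~\ref{lem:cylinder}. The support of $W$ has points near each $Rv_i/2$, and the $v_i$ are not all parallel. Hence $|a_R|\leq CR^\beta$ and $|a_R-a_{2R}|\leq C(h(R)+h(2R))$.

Fix $\gamma\in(\beta,1)$. Choose $R_k\to\infty$ such that $h(R)\leq2(R/R_k)^\gamma h(R_k)$ for all $R\geq R_k$. Set $W_k=W^{a_{R_k},R_k}$ and $\epsilon_k=h(R_k)/R_k$. Then $\epsilon_k\to0$, $W_k\to\C$, and
\begin{gather}
\dist(z,\C)\leq C\epsilon_k(1+|z|)^\gamma\quad\text{on }\spt W_k,\label{eq:upper}\\
\sup_{\spt W_k\cap B_2}\dist(\cdot,\C)\geq\epsilon_k.\label{eq:lower}
\end{gather}
For large $k$, both inequalities persist if $W_k$ is translated by $O(\epsilon_k)$. By Theorem~\ref{thm:tilt}, we may assume that the measures $\epsilon_k^{-2}|X^\perp|^2W_k$ converge to a Radon measure $\lambda$. Let $\mathcal A$ be the countable set of $y$ with $\lambda(\{yX\})>0$.

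\step{Step 1: the varifolds at scale $\epsilon_k$.}
Let $y_k\to y\notin\mathcal A$, and let $W'\in\V$ be a subsequential limit of $W_k^{y_kX,\epsilon_k}$. By \eqref{eq:upper}, its support lies within bounded distance of $\C$.

Every blow-down of $W'$, and every limit of $W_k^{y_kX,\rho_k}$ with $\epsilon_k\ll\rho_k\leq1$, is supported on $\spt\C$. By the constancy theorem, each has constant integer multiplicities on the arms. By continuity in the scale, these are the $m_i$. So $W'$ has blow-down $\C$.

Moreover $\int_{B_R}|X^\perp|^2\,dW'\leq\lambda(\{yX\})=0$ for every $R$. By Lemma~\ref{lem:cylinder}, $W'=\C+a$ for some $a\perp X$.

\step{Step 2: the translation does not depend on $y$.}
Put $p_k=y_kX+\epsilon_ka$, and fix $\rho$ and $K$. The barycentre $b$ vanishes on the axis of $\C$, because $\sum m_iv_i=0$. So $b(p_k,K\epsilon_k)=o(\epsilon_k)$ for $W_k$. Theorem~\ref{thm:tilt}, applied with the cone $\C+\epsilon_ka$, gives $\E(p_k,t)\leq C_\rho\epsilon_k^2/t^2$ for $t\leq\rho$. By \eqref{eq:bary},
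\begin{equation*}
|b(p_k,\rho)|\leq o(\epsilon_k)+C_\rho\epsilon_k/K.
\end{equation*}
Since $K$ is arbitrary, $b(p_k,\rho)=o(\epsilon_k)$.

Let $p_k'=y_k'X+\epsilon_ka'$ be another such sequence, along the same subsequence, with $y_k'\to y'\notin\mathcal A$. We compare $b(p_k',\rho)$ with $b(p_k,\rho)$ using \eqref{eq:bary2}. For large $\rho$, Theorem~\ref{thm:tilt} and \eqref{eq:upper} give $|\partial_Xb|\leq C\epsilon_k\rho^{\gamma-1}$ on the segment between the two points. On the same segment, the derivative of $b$ in $p$ converges to $-\mathcal N$, where $\mathcal N=\int\phi(|z|^2)N\,d\C$. Hence
\begin{equation*}
|\mathcal N(a'-a)|\leq C|y'-y|\,\rho^{\gamma-1}.
\end{equation*}
The matrix $\mathcal N$ is invertible on $\{X\}^\perp$. Letting $\rho\to\infty$ gives $a=a'$.

After passing to a subsequence and translating $W_k$ by $-\epsilon_ka$, we therefore have
\begin{equation}\label{eq:pinned}
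W_k^{y_kX,\epsilon_k}\to\C\qquad\text{whenever }y_k\to y\notin\mathcal A.
\end{equation}
The supports then converge locally in the Hausdorff sense.

\step{Step 3: a barrier on each arm.}
Fix an arm $H_i$ and write $z=yX+tv_i+w$, with $w\perp H_i$. Fix $R\geq2$ and $\delta>0$, and let
\begin{equation*}
U_k=\{|y|<R,\ K\epsilon_k<t<R,\ |w|<c_0t\}.
\end{equation*}
By \eqref{eq:upper}, $|w|\leq C_2R^\gamma\epsilon_k$ on $\spt W_k\cap\overline{U_k}$. We fix $K=K(R)$ so large that $\spt W_k$ does not meet the side $|w|=c_0t$ of $U_k$. We also arrange that every point of $\spt W_k\cap B_{R/2}$ lies in $\{|x|\leq2K\epsilon_k\}$ or in the set $U_k$ of some arm.

Let $\mathcal A_\delta\subset[-R,R]$ be the set of subsequential limits of the $y$-coordinates of points $z_k\in\spt W_k$ with $|x_k|\leq2K\epsilon_k$ and $\dist(z_k,\C)\geq\delta\epsilon_k$. It is compact, and it is contained in $\mathcal A$ by \eqref{eq:pinned}. Since $\mathcal A$ is countable, there is $0\leq g\in C_c^\infty(\R)$ with $g=2C_2R^\gamma$ on $\mathcal A_\delta$ and $\int g\leq\delta$. Let $\hat g$ be its Poisson extension to $\{t\geq0\}$, and put
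\begin{equation*}
\Psi(y,t)=\delta+\hat g(y,t)+C_2R^{\gamma-2}(y^2-2t^2+3Rt).
\end{equation*}
Then $\Delta\Psi<0$. For any unit vector $e\perp H_i$ and large $k$, we have $\langle e,z\rangle\leq\epsilon_k\Psi$ on $\spt W_k\cap\partial U_k$. On $|y|=R$ and $t=R$ this follows from the last term of $\Psi$. On $t=K\epsilon_k$ it follows from the definition of $\mathcal A_\delta$ and the choice of $g$.

Consider $G=\langle e,z\rangle-\epsilon_k\Psi+A\epsilon_k|w|^2$. For every two-plane $P$, with $\tau=|X^\perp|^2+|v_i^\perp|^2$,
\begin{equation*}
\tr(P\,D^2G)\geq\epsilon_k\big(-\Delta\Psi-C\|D^2\Psi\|_{L^\infty}\tau+2A\tau\big).
\end{equation*}
This is positive if $A$ is large, independently of $k$. Test stationarity with $\varphi(G)\nabla G$, where $\varphi\geq0$ is nondecreasing and vanishes below a level exceeding the maximum of $G$ on $\spt W_k\cap\partial U_k$. It follows that the maximum of $G$ on $\spt W_k\cap\overline{U_k}$ is attained on $\partial U_k$. Applying this to $\pm e$ for $e$ in an orthonormal basis, we obtain
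\begin{equation}\label{eq:barrier}
|w|\leq C\epsilon_k\Psi(y,t)+o(\epsilon_k)\qquad\text{on }\spt W_k\cap U_k.
\end{equation}

\step{Step 4: conclusion.}
We have $\hat g\leq\delta/t$. Taking $R$ large and $\delta$ small in \eqref{eq:barrier} shows that $\dist(\cdot,\C)=o(\epsilon_k)$ on $\spt W_k$, locally uniformly away from the axis. By \eqref{eq:upper} and the mass bound,
\begin{equation*}
\int_B\dist^2(z,\C)\,dW_k=o(\epsilon_k^2)\qquad\text{for every ball }B.
\end{equation*}
Theorem~\ref{thm:tilt} now gives $\lambda=0$. Thus $\mathcal A=\emptyset$, and we can repeat Step~3 with $g=0$. Then \eqref{eq:barrier} controls the distance to $\C$ on the sets $U_k$, and \eqref{eq:pinned} controls it on $\{|x|\leq2K\epsilon_k\}$. We obtain
\begin{equation*}
\limsup_{k\to\infty}\ \epsilon_k^{-1}\sup_{\spt W_k\cap B_2}\dist(\cdot,\C)\leq C(\delta+R^{\gamma-1}).
\end{equation*}
For small $\delta$ and large $R$, this contradicts \eqref{eq:lower}.
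\end{proof}

\subsection{Minimal surfaces}\label{sec:surfaces}

\begin{proof}[Proof of Theorem B]
Embed a neighbourhood of the point $o$ isometrically in $\R^n$. Let $\mu_k$ be the area measure of $\Sigma_k$ and let $P_k$ be its tangent projection. Define blow-up limits and $\V$ as before, omitting the condition on $\eps_k$. The local mass bound, \eqref{eq:stationary} and \eqref{eq:mono} are standard. Allard's compactness theorem replaces Theorem~\ref{thm:PS}(3), and Lemma~\ref{lem:stable} follows by passing to the limit in the second variation formula.

The Higgs structure was otherwise used in only two places, both in the proof of Proposition~\ref{prop:neck}. In Step~1, Theorem~\ref{thm:Badran} gave a lower bound for admissible radii. Now we only need such a bound for each fixed $k$. Replace (b) by the requirement that no sum of planes in $\V$ or in its ambient space, with the same mass bound, be within $\theta$ of $\C$. Blow-ups of a fixed proper immersion, with centres in a compact set, are finite sums of affine planes. Their blow-downs are sums of planes through the origin, so admissible radii cannot tend to zero.

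In Step~3, Theorem~\ref{thm:PS}(2) controlled the derivative of the angular cutoff $\omega$. This term now vanishes for large $k$, by $(*)$ and the lower density bound. The rest of the proof is unchanged.
\end{proof}

\end{document}
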